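\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\li}{\operatorname{log\,index}}

\begin{document}

\title[Local hyperbolicity at large primes]{Rationally hyperbolic complexes are $\Z/p^r$-hyperbolic at all but finitely many primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huang and Theriault conjectured that, for every prime $p$ and every $r\geq1$, the number of $\Z/p^r$-summands in the homotopy groups of a rationally hyperbolic finite complex grows exponentially. We prove this for every such complex, for all $r$ and all primes above an explicit bound, and we identify the growth rate. At these primes the loop space splits off exponentially many loop spaces of spheres. Both results come from an approximation theorem: at large primes, the homotopy groups of a simply-connected finite complex agree with the stable homotopy groups of a wedge of spheres and Moore spaces, up to an error of arbitrarily small exponential growth.
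\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply-connected finite $CW$-complex. It is \emph{rationally hyperbolic} if $\pi_*(X)\otimes\Q$ is infinite dimensional, and \emph{rationally elliptic} otherwise. For a graded vector space $V$ of finite type put $\li(V)=\limsup_n\frac1n\log\dim V_n$. If $X$ is rationally hyperbolic then
\[\alpha=\li(\pi_*(X)\otimes\Q)\]
is positive and finite \cite{FHT2}. This paper studies the effect of this rational growth on the torsion in $\pi_*(X)$. The relevant notion is due to Huang and Wu \cite{HW}.

\begin{definition}
Let $t_N(p^r)$ count the summands isomorphic to $\Z/p^r$ in a cyclic decomposition of $\bigoplus_{n\leq N}\pi_n(X)$. The space $X$ is \emph{$\Z/p^r$-hyperbolic} if $\liminf_N\frac1N\log t_N(p^r)>0$.
\end{definition}

Huang and Theriault proposed the following strengthening of the hyperbolic half of Moore's Conjecture.

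\begin{conjecture}[Conjecture 1.6 in \cite{HT}]\label{conj}
A rationally hyperbolic simply-connected finite $CW$-complex is $\Z/p^r$-hyperbolic for every prime $p$ and every $r\geq1$.
\end{conjecture}

The conjecture asks for summands of order \emph{exactly} $p^r$, so it does not follow from producing elements of large order. Boyde \cite{Bo} proved it for a wedge of two spheres. At all but finitely many primes, Huang and Theriault \cite[Corollary 5.3]{HT} proved it for spaces $X$ in a cofibration $\Sigma A\to X\to X'$ of finite complexes in which $A$ and $X'$ are rationally nontrivial and $\Omega X\to\Omega X'$ has a right homotopy inverse. Further cases involving inert maps and Poincar\'e duality complexes are in \cite{Hu,BCHST}, and polyhedral products are considered in \cite{El,SV}. These results rest on loop space decompositions supplied by extra structure on $X$. Our main theorem needs no extra structure. For $\varepsilon>0$ and $b\geq1$ put
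\[\Pi(\varepsilon,b)=2+\frac1\varepsilon\log\frac{320\,b}{1-e^{-\varepsilon}}.\]

\begin{theorem}\label{main}
Let $X$ be a rationally hyperbolic simply-connected finite $CW$-complex of dimension at most $d$. Let $p\geq5$ be a prime such that
\[2p-2\geq d\qquad\text{and}\qquad p>\Pi(\alpha,b),\quad\text{where } b=\dim\widetilde H_*(X;\F).\]
The following hold:
\begin{enumerate}
\item[(a)] $X$ is $\Z/p^r$-hyperbolic for every $r\geq1$, and $\liminf_N\frac1N\log t_N(p^r)\geq\alpha$;
\item[(b)] $\limsup_N\frac1N\log t_N(p^r)$ equals the log index of the $r$-th page of the mod-$p$ cohomology Bockstein spectral sequence of $\Omega X$;
\item[(c)] there is a $p$-local homotopy equivalence
\[\Omega X\simeq Y\times\prod_{k\geq1}(\Omega S^{2k+1})^{m_k}\]
for some space $Y$, with $\limsup_k\frac{1}{2k+1}\log m_k=\alpha$.
\end{enumerate}
\end{theorem}

Since $b$ is at most the number of cells of $X$, only finitely many primes are excluded. We do not settle Conjecture~\ref{conj} at those primes. Away from torsion in $H_*(X;\Z)$, the bound can be made to depend on the dimension alone. This removes the cofibration from \cite[Theorem 1.5(c)]{HT}.

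\begin{theorem}\label{uniform}
For each $d$ there is an integer $p(d)$ with the following property. If $X$ is a rationally hyperbolic simply-connected finite $CW$-complex of dimension at most $d$, $p\geq p(d)$ is prime, and $H_*(X;\Z)$ has no $p$-torsion, then (a), (b) and (c) of Theorem~\ref{main} hold.
\end{theorem}

Part (c) should be compared with the theorem of McGibbon and Wilkerson \cite{MW} that, for elliptic $X$ and almost all primes, $\Omega X$ is a product of spheres and loops on spheres. The difficulty in the hyperbolic case is that $H_*(\Omega X;\Z)$ may have torsion at every prime \cite{FHT3}. Stelzer \cite{St} showed that there is no homotopy exponent at large primes when this torsion is absent. In general, Scott \cite{Sc} identified the failure of primitive homology classes to be spherical as an obstruction to the product decompositions proposed by Anick \cite{An2}. We do not try to make such obstructions vanish. Instead we show that there are few of them, by proving the following result about arbitrary finite complexes.

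\begin{theorem}\label{approx}
Let $X$ be a simply-connected finite $CW$-complex of dimension at most $d$, and let $\varepsilon>0$. Let $p\geq5$ be a prime with $2p-2\geq d$ and $p\geq\Pi(\varepsilon,b)$, where $b\geq\max(1,\dim\widetilde H_*(X;\F))$. Then, localized at $p$, there is a finite type wedge $Z$ of spheres and Moore spaces and a map
\[\varphi\colon\Omega X\longrightarrow\Omega^\infty\Sigma^\infty Z\]
such that, for every $n\geq1$, the kernel and the cokernel of $\varphi_*\colon\pi_{n+1}(X)\to\pi_n^s(Z)$ are each generated by at most $e^{\varepsilon n}$ elements.
\end{theorem}

The idea is to choose $Z$ so that its cells match the algebra generators of $H^*(\Omega X;\F)$. Every discrepancy between the two sides of $\varphi$ then comes from a $p$-th power or a Dyer--Lashof operation. A discrepancy in degree $n$ can thus be charged to a class of degree at most $n/p$, and for large $p$ such classes are far less numerous than the rational homotopy classes in degree $n$.

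The paper is organized as follows. Section~\ref{sec:split} gives a suspension splitting that is used to build maps out of $\Omega X$. In Section~\ref{sec:bock} we construct $Z$, and in Section~\ref{sec:approx} we prove Theorem~\ref{approx}. Section~\ref{sec:rational} collects the rational input. Theorems~\ref{main} and~\ref{uniform} are proved in Section~\ref{sec:torsion}.

\section{The double suspension of $\Omega X$}\label{sec:split}

From now on $p$ is an odd prime, $X$ is a simply-connected finite $CW$-complex of dimension at most $d$, and $G$ is the $p$-localization of $\Omega X$. Homology and homotopy groups are $p$-local. Write $P^{n+1}(p^r)=S^n\cup_{p^r}e^{n+1}$.

We work in the $\infty$-categories of pointed spaces and of chain complexes over $\Zp$. For a connective complex $V$, let $K(V)$ be the generalized Eilenberg--Mac Lane space with $\pi_*K(V)=H_*(V)$. The functor $K$ is right adjoint to the reduced chain functor $\widetilde C$. Let $ev\colon\Sigma K(V)\to K(V[1])$ be the natural map.

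The first lemma gives a functorial substitute for a wedge of Moore spaces. It uses the standard device of splitting a suspension by self-maps, as in \cite{Co}.

\begin{lemma}\label{functorT}
There is a functor $T$ from connective complexes to pointed spaces, with $T(0)=*$, and a natural factorization $\Sigma K(V)\to T(V)\to K(V[1])$ of $ev$, with the following property. Let $V$ have finite type and homology in degrees $\geq m$, where $m\geq2$. Let $W$ be a simply-connected $p$-local space. If $W\to T(V)$ is a map whose composite to $K(V[1])$ is adjoint to an equivalence $\widetilde C(W)\to V[1]$, then $W\to T(V)$ is $(m+2p-2)$-connected.
\end{lemma}

\begin{proof}
Let $\lambda\in\Z$ be a primitive root mod $p$ and put $q(t)=\prod_{i=2}^{p-1}(t-\lambda^i)$. Using the suspension coordinate to add maps, let $f$ be the composite of the natural self-maps $\Sigma K(\lambda)-\lambda^i\cdot\mathrm{id}$ of $\Sigma K(V)$, for $2\leq i\leq p-1$. Let $T(V)$ be the telescope of $f$. There is a natural homotopy $ev\circ f\simeq q(\lambda)\,ev$, and $q(\lambda)$ is a unit in $\Zp$. Hence $ev$ extends naturally over $T(V)$.

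Let $V$ and $W$ be as in the statement. By Cartan's calculation \cite{Ca}, in degrees below $m+2p-2$ the algebra $H^*(K(V);\F)$ is the free graded commutative algebra on $H^*(V;\F)$. Products of $p$ or more generators lie outside this range, since $pm\geq m+2p-2$. On the suspension of a $j$-fold product, $f^*$ is multiplication by $q(\lambda^j)$. This is a unit for $j=1$ and is zero for $2\leq j\leq p-1$. So $\widetilde H_i(T(V);\F)$ and $H_i(V[1];\F)$ have the same dimension for $i\leq m+2p-2$. The same argument applies with rational coefficients.

By hypothesis $H_i(T(V))\cong H_i(W)\oplus H_i(T(V),W)$. For $i\leq m+2p-2$ the second summand is therefore a $p$-divisible torsion group. But $H_i(T(V))$ is the colimit of a finitely generated $\Zp$-module along an endomorphism, so its torsion is finite. Thus $H_i(T(V),W)=0$ in this range. Both spaces are simply-connected and $p$-local, so the lemma follows.
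\end{proof}

For finite complexes, large prime splittings of suspensions appear in \cite[Lemma 5.1]{HT} and \cite[Section 2]{Hu}. The space $G$ is usually infinite dimensional, so we carry out the obstruction theory over $X$ instead.

\begin{proposition}\label{split}
If $d\leq2p-2$ then $\Sigma^2G$ is homotopy equivalent to a finite type wedge of $p$-local spheres and Moore spaces.
\end{proposition}

\begin{proof}
A \emph{local system} is a functor on $X$, regarded as an $\infty$-groupoid. Let $P(x)$ be the space of paths from the basepoint $x_0$ to $x$, and let $C$ be the local system of $\Zp$-chains on $P$. As $X$ is simply-connected, the homology local systems of $C$ are constant, with values $H_n=H_n(G)$. Let $M_0=S^0$. For $n\geq1$ let $M_n$ be a finite wedge of spaces $S^n$ and $P^{n+1}(p^r)$ with $\widetilde C(M_n)\simeq H_n[n]$.

Fix $N\geq1$. For $0\leq n\leq N+1$ let $V_n=(\tau_{\geq n}\tau_{\leq N}C)[1]$. There are cofibration sequences of local systems
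\begin{equation}\label{tri}
H_n[n]\longrightarrow V_{n+1}\longrightarrow V_n.
\end{equation}
By downward induction we construct local systems $W_n$ of pointed spaces and maps $W_n\to T(V_n)$ such that:
\begin{enumerate}
\item[(i)] $W_n(x)$ is the $p$-localization of $\bigvee_{i=n}^N\Sigma^2M_i$, up to homotopy;
\item[(ii)] the composite $W_n\to K(V_n[1])$ is adjoint to an equivalence.
\end{enumerate}

Start with $W_{N+1}=*$. Given $W_{n+1}$, regard $\Sigma M_n$ as a constant local system and consider
\[\Sigma M_n\longrightarrow\Sigma K(H_n[n])\longrightarrow T(H_n[n])\longrightarrow T(V_{n+1}).\]
By Lemma~\ref{functorT} with $m=n+2$, the map $W_{n+1}\to T(V_{n+1})$ is $(n+2p)$-connected at each point. As $\dim\Sigma M_n\leq n+2$, the pointwise lifts of the displayed map form a fibration over $X$ with $(2p-3)$-connected fibres. Since $d\leq2p-2$, this fibration has a section, which is a lift $g\colon\Sigma M_n\to W_{n+1}$.

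Let $W_n$ be the $p$-localized cofibre of $g$. At each point $g$ is null homotopic, because $W_{n+1}(x)$ is $(n+2)$-connected. This gives (i). Applying $T$ to the pushout square defining \eqref{tri} gives a map $W_n\to T(V_n)$. Passing to $K(-[1])$ and taking adjoints gives a map from the cofibration sequence $\widetilde C(\Sigma M_n)\to\widetilde C(W_{n+1})\to\widetilde C(W_n)$ to the shift of \eqref{tri}. It is an equivalence on the first two terms, which gives (ii).

Now $\widetilde C(W_0)\simeq(\tau_{\leq N}C)[2]$. Choose $S^2\to W_0(x_0)$ representing $1\in H_0$. By the Yoneda lemma it extends to a map of local systems $\Sigma^2P_+\to W_0$. The induced map $C\to\tau_{\leq N}C$ is the truncation, again by the Yoneda lemma, since both maps send $1$ to $1$. Hence $\Sigma^2G_+\to W_0(x_0)$ is $(N+3)$-connected after localization. The wedge summand $\Sigma^2M_N$ has dimension at most $N+3$, so its inclusion lifts. We obtain a map $\Sigma^2M_N\to\Sigma^2G$ inducing an isomorphism on $H_{N+2}$. The wedge sum of these maps over all $N\geq1$ is a homology isomorphism.
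\end{proof}

\begin{corollary}\label{realize}
Suppose that $d\leq2p-2$ and $n\geq1$. Localized at $p$, the following hold:
\begin{enumerate}
\item[(a)] every homomorphism $H_n(G)\to\Zp$ is induced by a map $\Sigma^2G\to S^{n+2}$;
\item[(b)] every class in $H^n(G;\Zp)$ or $H^n(G;\Z/p^r)$ is the pullback of the fundamental class along a stable map from $G$ to $S^n$ or $P^{n+1}(p^r)$, respectively;
\item[(c)] $p$-th powers vanish in $\widetilde H^*(G;\F)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate. A class as in (b) is supported on wedge summands of $\Sigma^\infty G$ of dimension at most $n+1$. On these it lifts to the Moore spectrum, whose fundamental class is an $(n+1)$-connected map. Part (c) holds because the reduced powers $\mathcal P^i$, $i\geq1$, vanish on a wedge of Moore spaces.
\end{proof}

The vanishing of $p$-th powers at large primes is a theorem of Anick \cite{An1}.

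\section{Indecomposables in the Bockstein spectral sequence}\label{sec:bock}

Let $\{E_r,d_r\}$ be the mod-$p$ cohomology Bockstein spectral sequence of $G$. It is a spectral sequence of connected commutative Hopf algebras of finite type \cite{Br1}. For a connected algebra $E$, write $QE$ for its indecomposables. For a positively graded vector space $U$, write $B(U)$ for the free graded commutative algebra on $U$ modulo $p$-th powers of positive degree elements. By Borel's theorem \cite{MM}, a connected commutative Hopf algebra $E$ of finite type over $\F$ in which these $p$-th powers vanish is isomorphic to $B(QE)$ as an algebra.

Taking indecomposables does not commute with taking homology. The next lemma bounds the failure. Its proof is a quantitative form of Browder's use of biprimitive Hopf algebras \cite{Br2}.

\begin{lemma}\label{hopf}
Let $(E,\partial)$ be a connected commutative differential Hopf algebra of finite type over $\F$, with $\partial$ of degree $+1$, in which $p$-th powers of positive degree elements vanish. In degree $n$, the kernel and the cokernel of the natural map $QH(E)\to H(QE)$ each have dimension at most
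\[\rho(n)=\sum_{1\leq j\leq n/p}\operatorname{rank}(\partial\colon E^j\to E^{j+1}).\]
\end{lemma}

\begin{proof}
Filter $E$ by powers of the augmentation ideal. This gives a spectral sequence of Hopf algebras $\{\mathcal E_s,\partial_s\}_{s\geq0}$ converging to $H(E)$, in which $\partial_s$ raises filtration by $s$. We have $\mathcal E_0=B(U_0)$, where $U_0=QE$ is primitive and lies in filtration $1$.

Suppose that $\mathcal E_s=B(U_s)$ with $U_s$ primitive. Then $U_s$ is the whole space of primitives, so it is preserved by $\partial_s$. Split the complex $U_s$ as the sum of its homology and of pairs $\{x,y=\partial_sx\}$. The homology of $B(x,y)$ is an exterior algebra on one class $w$, necessarily primitive, where
\[w=x^{p-1}y\ \text{ if $|x|$ is even},\qquad w=xy^{p-1}\ \text{ if $|x|$ is odd}.\]
Thus $\mathcal E_{s+1}=B(U_{s+1})$, where $U_{s+1}$ is the sum of $H(U_s)$ and the span of these \emph{new classes} $w$. Each new class has odd degree greater than $p|x|$, and filtration greater than $1$.

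Let $c_n$ be the number of new classes of degree $n$ created at all stages, and let $a_n$ be the number created at $s=0$. Then $\sum_{i\leq n+1}a_i\leq\rho(n)$. For $s\geq1$ each $y$ has filtration greater than $1$, so it uses up one dimension contributed by an earlier new class. In particular $|y|$ is odd and $|w|=p(|y|-1)+1>|y|$. Hence $c_n\leq a_n+c_{(n-1)/p+1}$ for $n>1$, the last term being zero if its index is not an integer. Iterating gives $c_n\leq\sum_{i\leq n}a_i$. So $c_n$ and $c_{n+1}$ are both at most $\rho(n)$.

The image of $QH(E)\to H(QE)$ is the filtration $1$ part of $U_\infty$. Its codimension in degree $n$ is the number of filtration $1$ classes $x$ of degree $n$ paired at stages $s\geq1$, which is at most $c_{n+1}$. Lifts of a basis of $U_\infty$ generate $H(E)$, and the part of $U_\infty$ in degree $n$ and filtration greater than $1$ has dimension at most $c_n$. So the kernel has dimension at most $c_n$.
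\end{proof}

Put
\[D(n)=\sum_{1\leq j\leq n/p}\dim H^j(G;\F).\]
For a space $Z$, write $\widetilde E_r(Z)$ for its reduced cohomology Bockstein spectral sequence.

\begin{proposition}\label{wedge}
If $d\leq2p-2$ then there is a finite type wedge $Z$ of $p$-local spheres $S^n$ and Moore spaces $P^{n+1}(p^s)$, with $n\geq1$, and a map $\theta\colon\Sigma^\infty G\to\Sigma^\infty Z$ such that:
\begin{enumerate}
\item[(a)] the induced map $\widetilde H^*(Z;\F)\to QH^*(G;\F)$ is surjective;
\item[(b)] $|\dim\widetilde E_r^n(Z)-\dim(QE_r)^n|\leq2D(n)$ for all $r,n\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $r$, choose homogeneous classes $x\in E_r$ such that the $d_rx$ give a basis for the boundaries in $QE_r$. Represent each $x$ by a class in $H^{|x|}(G;\Z/p^r)$ and, by Corollary~\ref{realize}(b), by a stable map to $P^{|x|+1}(p^r)$. Similarly, represent a basis of $QE_\infty$ by stable maps to spheres. There are finitely many choices in each degree, so they assemble into a stable map from $G$ to a finite type wedge $Z_0$. Let $\theta_r\colon\widetilde E_r(Z_0)\to QE_r$ be the induced chain maps.

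We have $\widetilde E_r(Z_0)=A_r\oplus\widetilde E_{r+1}(Z_0)$, where the acyclic complex $A_r$ comes from the mod-$p^r$ Moore spaces. By construction $\theta_r$ embeds $A_r$ as an acyclic subcomplex containing all the boundaries. The quotient of $QE_r$ by this subcomplex is $H(QE_r)$. Therefore $\theta_r$ has the same kernel and cokernel as the composite
\[\widetilde E_{r+1}(Z_0)\xrightarrow{\theta_{r+1}}QE_{r+1}=QH(E_r)\longrightarrow H(QE_r).\]
In a fixed degree $n$, the map $\theta_r$ is an isomorphism for large $r$. By Corollary~\ref{realize}(c), Lemma~\ref{hopf} applies to every $E_r$. Downward induction shows that the kernel and the cokernel of each $\theta_r$ in degree $n$ have dimension at most
\[\sum_{1\leq j\leq n/p}\ \sum_{s\geq1}\operatorname{rank}(d_s\colon E_s^j\to E_s^{j+1})\leq D(n).\]

Finally, lift a basis of the cokernel of $\theta_1$ to $H^*(G;\F)$, represent these classes by stable maps to mod-$p$ Moore spaces, and add those spaces to $Z_0$ to form $Z$. Then (a) holds. The pages with $r\geq2$ are unchanged, and
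\[0\leq\dim\widetilde H^n(Z;\F)-\dim(QE_1)^n\leq D(n)+D(n-1).\]
This gives (b).
\end{proof}

\section{Approximating $\Omega X$ by an infinite loop space}\label{sec:approx}

For a space $Y$ of finite type let $h_Y(z)=\sum_n\dim\widetilde H_n(Y;\F)z^n$. We use two elementary coefficientwise bounds. A connected algebra whose generators have Hilbert series $s(z)$ has Hilbert series at most $1/(1-s(z))$. If $Y$ is simply-connected, then the cobar construction gives
\begin{equation}\label{cobar}
1+h_{\Omega Y}(z)\leq\frac{1}{1-h_Y(z)/z}.
\end{equation}
For a finitely generated $\Zp$-module $A$, let $\mu(A)$ be its minimal number of generators. This does not increase on passing to submodules or quotients, and it is subadditive in extensions.

We first show that small homology forces small homotopy. General bounds of this kind are due to Henn \cite{He} and to Burklund and Senger \cite{BS}. The case we need has a short direct proof.

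\begin{lemma}\label{small}
Let $0<z<1$ satisfy $z^{2p-2}/(1-z)\leq z/11$. If $F$ is a simply-connected $p$-local space of finite type with $h_F(z)\leq z/10$, then
\[\sum_n\mu(\pi_n(F))z^n\leq2h_F(z).\]
\end{lemma}

\begin{proof}
Let $K=K(\widetilde C(F))$ and let $F'$ be the homotopy fibre of the Hurewicz map $F\to K$. Put $f=h_F(z)$ and $g=h_K(z)$. Let $a$ be the value at $z$ of the Hilbert series of $H_*(H\Z;\F)$. This algebra has one generator in each of the degrees $2p^i-2$ and $2p^i-1$ for $i\geq1$, so the hypothesis on $z$ gives $a\leq1+z/10$. Thus $fa\leq0.11z$.

By \cite{Ca}, the algebra $H^*(K;\F)$ is generated by classes pulled back from the cohomology of the Eilenberg--Mac Lane spectrum of $\widetilde C(F)$. The Hilbert series of that cohomology has value $fa$. Hence
\[g\leq\frac{fa}{1-fa}\leq\frac z8,\qquad g-f\leq f\,\frac{a-1+fa}{1-fa}\leq\frac{fz}4.\]
The map $F\to K$ is split injective on homology, so the Hilbert series of $H_*(K,F;\F)$ has value $g-f$. The Serre spectral sequence of the path fibration over the pair $(K,F)$ has $E^2$-term $H_*(K,F;\F)\otimes H_*(\Omega K;\F)$ and converges to $\widetilde H_{*-1}(F';\F)$. With \eqref{cobar} this gives
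\[h_{F'}(z)\leq\frac{g-f}{z}\cdot\frac1{1-g/z}\leq\frac f2.\]

By the Hurewicz theorem, the connectivity of $F'$ exceeds that of $F$. Also $\mu(\pi_n(F))\leq\dim\widetilde H_n(F;\F)+\mu(\pi_n(F'))$. Repeating the argument with $F'$ in place of $F$, and continuing, bounds the sum in the statement by $f+f/2+f/4+\cdots$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{approx}]
Put $z=e^{-\varepsilon}$. The condition $p\geq\Pi(\varepsilon,b)$ says that
\begin{equation}\label{zcond}
320\,b\,z^{p-2}\leq1-z.
\end{equation}
In particular $z$ satisfies the hypothesis of Lemma~\ref{small}. Take $Z$ and $\theta$ from Proposition~\ref{wedge}. Let $A=\Omega^\infty\Sigma^\infty Z$, let $\varphi\colon G\to A$ be adjoint to $\theta$, and let $F$ be its homotopy fibre. We will apply Lemma~\ref{small} to $F$. In this proof, homology and cohomology have coefficients in $\F$.

\smallskip\noindent\emph{Step 1: a change of rings.}
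The evaluation map $\Sigma^\infty A\to\Sigma^\infty Z$ embeds $\widetilde H^*(Z)$ in the primitives of $H^*(A)$. These classes have trivial $p$-th powers, since reduced powers vanish on $Z$. Choose a graded subspace $U\subset\widetilde H^*(Z)$ mapping isomorphically to $QH^*(G)$, and let $S\subset H^*(A)$ be the sub-Hopf algebra it generates. Then $S$ is a quotient of $B(U)$ and surjects onto $H^*(G)\cong B(U)$. So $\varphi^*$ restricts to an algebra isomorphism $S\cong H^*(G)$.

By \cite[Theorem 4.4]{MM}, $H^*(A)$ is free over $S$. Put $R=H^*(A)\otimes_S\F$. Then $H^*(G)\otimes^{\mathbb L}_{H^*(A)}R\simeq H^*(G)\otimes^{\mathbb L}_S\F\simeq\F$, and therefore
\begin{equation}\label{tor}
\operatorname{Tor}^{H^*(A)}(H^*(G),\F)\cong\operatorname{Tor}^R(\F,\F).
\end{equation}
The Hilbert series of $R$ is $R(z)=(1+h_A(z))/(1+h_G(z))$.

\smallskip\noindent\emph{Step 2: the size of $R$.}
By \eqref{cobar}, $\dim H^j(G)\leq b^j$. Put $q_n=\dim(QH^*(G))^n$ and $u_n=\dim\widetilde H^n(Z)$, so that $0\leq u_n-q_n\leq2D(n)$.

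By \cite[I.4]{CLM}, $H_*(A)$ is a free graded commutative algebra. Its generators are a basis of $\widetilde H_*(Z)$, together with certain classes $\beta^eQ^iy$ in which $y$ is another generator, $e\in\{0,1\}$ and $2i>|y|$. Such a class has degree $|y|+2i(p-1)-e>p|y|$, and it is determined by $y$ and its degree. So if $\gamma_n$ is the number of generators of degree $n$, then
\[0\leq\gamma_n-u_n\leq\sum_{1\leq j\leq n/p}\gamma_j.\]
It follows by induction that $\gamma_n\leq(2b)^n$. Indeed, $\gamma_n\leq b^n+3\sum_{1\leq j\leq n/p}(2b)^j$. The sum is empty for $n<p$, and for $n\geq p\geq5$ the right side is at most $b^n+6(2b)^{n/5}\leq(2b)^n$.

Since $H^*(G)\cong B(U)$, the series $R(z)$ is that of a free graded commutative algebra with
\[s_n=(\gamma_n-u_n)+(u_n-q_n)+q'_n\leq4\sum_{1\leq j\leq n/p}(2b)^j\]
generators in degree $n$. Here $q'_n=q_{n/p}$ if $2p$ divides $n$, and $q'_n=0$ otherwise. By \eqref{zcond},
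\begin{equation}\label{sparse}
\sum_ns_nz^n\leq\frac4{1-z}\sum_{j\geq1}(2bz^p)^j\leq\frac{16\,bz^p}{1-z}\leq\frac{z^2}{20}.
\end{equation}
Hence $R(z)-1\leq z^2/19$.

\smallskip\noindent\emph{Step 3: the fibre.}
As $s_n=0$ for $n<p$, the map $\varphi$ is a mod-$p$ homology isomorphism in degrees below $p$. Its source and target are connected $p$-local $H$-spaces of finite type and $p\geq5$, so $F$ is simply-connected. Both spaces are nilpotent, so $\pi_1(A)$ acts nilpotently on each $H_i(F)$ \cite[II.4--5]{BK}. By Dwyer's theorem \cite{Dw}, the Eilenberg--Moore spectral sequence with $E_2$-term \eqref{tor} converges strongly to $H^*(F)$. Bounding $\operatorname{Tor}^R(\F,\F)$ by the bar construction gives
\[h_F(z)\leq\frac{1}{1-(R(z)-1)/z}-1\leq\frac z{18}.\]
Lemma~\ref{small} now shows that $\mu(\pi_n(F))\leq z^{-n}=e^{\varepsilon n}$ for all $n$. The kernel of $\pi_n(\varphi)$ is a quotient of $\pi_n(F)$ and its cokernel is a submodule of $\pi_{n-1}(F)$, so the theorem follows.
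\end{proof}

\section{Growth in rational homotopy groups}\label{sec:rational}

In this section $X$ is rationally hyperbolic. Let $(\Lambda V,\partial)$ be its minimal Sullivan model, so that $\dim V^i=\dim\pi_i(X)\otimes\Q$. We recall two facts.

\begin{theorem}[\cite{FHT2} and Theorem 33.3 in \cite{FHT1}]\label{FHT}
The following hold:
\begin{enumerate}
\item[(a)] for each $\delta>0$ and all large $k$, $\sum_{i=k+2}^{k+d}\dim V^i\geq e^{(\alpha-\delta)k}$;
\item[(b)] any $d$ consecutive integers $i\geq2$ include one with $V^i\neq0$.\qed
\end{enumerate}
\end{theorem}

The next lemma is the argument used by F\'elix, Halperin and Thomas to prove exponential growth \cite[Section 33]{FHT1}. We repeat it in order to keep track of degrees and constants. Put $\kappa=d(d+1)^{d+1}$.

\begin{lemma}\label{cat}
Let $k\geq2$ and let $U\subset\bigoplus_{i=k}^{2k-2}V^i$ be a graded subspace of dimension $u>d$. Then for some $l$ with $2\leq l\leq d+1$ we have $\sum_i\dim V^i\geq u^l/\kappa$, where the sum is over those $i$ with $(\Lambda^lU)^{i+1}\neq0$.
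\end{lemma}

\begin{proof}
By the mapping theorem \cite[Theorem 29.5]{FHT1}, the quotient $(\Lambda V^{\geq k},\bar\partial)$ has category at most $d$. The elements of $U$ are $\bar\partial$-cocycles for degree reasons, so $\Lambda^{d+1}U$ consists of coboundaries. Choose a graded complement $U'$ to $U$ in $V^{\geq k}$, and let $\pi\colon\Lambda V^{\geq k}\to\Lambda U$ be the algebra map killing $U'$. The image of $\pi\bar\partial$ lies in the ideal generated by $\pi\bar\partial(U')$. So if $J_l\subset\Lambda^lU$ is the image of the word length $l$ component of $\pi\bar\partial|_{U'}$, then
\[\Lambda^{d+1}U=\sum_{l=2}^{d+1}J_l\cdot\Lambda^{d+1-l}U.\]
The left side has dimension at least $\binom u{d+1}\geq(u/(d+1))^{d+1}$, while $\dim\Lambda^jU\leq u^j$. Hence $\dim J_l\geq u^l/\kappa$ for some $l$.
\end{proof}

\begin{corollary}\label{ratcor}
The following hold:
\begin{enumerate}
\item[(a)] $\li(V^{\mathrm{odd}})=\alpha$;
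\item[(b)] there is a constant $c>0$, depending only on $d$, such that $\alpha\geq c\log b_0$, where $b_0=\dim\widetilde H_*(X;\Q)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $k$ is even and $\dim V^k>d$, apply Lemma~\ref{cat} to $U=V^k$. It gives $l\geq2$ with $\dim V^{lk-1}\geq(\dim V^k)^l/\kappa$. As $lk-1$ is odd and $\alpha>0$, part (a) follows.

For (b), put $\lambda_k=\sum_{i=k}^{2k-2}\dim V^i$. If $\lambda_k>\kappa$, then Lemma~\ref{cat} gives $l\geq2$ with
\[\lambda_{lk-1}/\kappa\geq\lambda_k^l/\kappa^2\geq(\lambda_k/\kappa)^l.\]
Iterating gives an increasing sequence of indices $k$ along which $\frac1k\log(\lambda_k/\kappa)$ does not decrease. Therefore
\begin{equation}\label{alphabound}
\alpha\geq\frac1{2k}\log\frac{\lambda_k}\kappa\qquad\text{whenever }\lambda_k>\kappa.
\end{equation}
By Theorem~\ref{FHT}(b), $\lambda_k\geq2\kappa$ for $k=2d\kappa+1$. So $\alpha$ is bounded below by a positive constant depending only on $d$. This proves (b) for $b_0$ below any bound depending on $d$.

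On the other hand, $b_0\leq\dim(\Lambda V)^{\leq d}\leq(1+\dim V^{\leq d})^d$. So $\lambda_k\geq(b_0^{1/d}-1)/d$ for some $k\leq d$. If $b_0$ is large in terms of $d$, then $\lambda_k/\kappa\geq b_0^{1/2d}$, and \eqref{alphabound} gives $\alpha\geq(\log b_0)/4d^2$.
\end{proof}

\section{Torsion summands in homotopy groups}\label{sec:torsion}

We first show that all but a few of the rational homotopy classes of $X$ carry copies of the stable stems $\pi_j^s$, localized at $p$. Put $\ell_n=\dim\pi_{n+1}(X)\otimes\Q$.

\begin{theorem}\label{retract}
Under the hypotheses of Theorem~\ref{approx}, there are integers $k_n\geq0$ with
\[\ell_n-2e^{\varepsilon n}\leq k_n\leq\ell_n\]
such that, localized at $p$:
\begin{enumerate}
\item[(a)] $(\pi_j^s)^{k_n}$ is a direct summand of $\pi_{n+j+1}(X)$ whenever $n\geq j+2$;
\item[(b)] $\Omega X\simeq Y\times\prod_{n\ \mathrm{even}}(\Omega S^{n+1})^{k_n}$ for some space $Y$.
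\end{enumerate}
\end{theorem}

\begin{proof}
Let $\sigma_n$ be the number of $n$-spheres in the wedge $Z$. The bound on the kernel of $\varphi_*$ gives $\sigma_n\geq\ell_n-e^{\varepsilon n}$. Consider
\[\chi\colon\pi_n(G)\xrightarrow{\varphi_*}\pi_n^s(Z)\longrightarrow H_n(Z)/\mathrm{torsion}\cong\Zp^{\sigma_n}.\]
The second map is onto, so the cokernel of $\chi$ is generated by at most $e^{\varepsilon n}$ elements. Let $k_n$ be the rank of $\chi$ modulo $p$. Then $\sigma_n-e^{\varepsilon n}\leq k_n\leq\ell_n$.

The map $\chi$ factors through the Hurewicz map of $G$. So there are maps $a_i\colon S^n\to G$ and homomorphisms $H_n(G)\to\Zp$, for $1\leq i\leq k_n$, which are dual to one another. By Corollary~\ref{realize}(a), the homomorphisms are induced by maps $g_i\colon\Sigma^2G\to S^{n+2}$, and $g_i\circ\Sigma^2a_{i'}$ has degree $\delta_{ii'}$. The resulting composite
\[\pi_{n+j}(S^n)^{k_n}\longrightarrow\pi_{n+j}(G)\longrightarrow\pi_{n+j+2}(S^{n+2})^{k_n}\]
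is the double suspension on each summand. It is an isomorphism for $n\geq j+2$, which proves (a).

For (b), let $n$ be even. As $p$ is odd, $S^{n+1}$ is a $p$-local retract of $\Omega S^{n+2}$, so the adjoint of $g_i$ gives a map $G\to\Omega^2S^{n+2}\to\Omega S^{n+1}$. Let $L=\prod_{n\text{ even}}(\Omega S^{n+1})^{k_n}$ and let $\rho\colon G\to L$ have these maps as its components. Extend each $a_i$ to a loop map $\Omega S^{n+1}\to G$, and multiply these in a fixed order to obtain $\iota\colon L\to G$.

The ring $H^*(L;\Zp)$ is the divided power algebra on one class $x$ for each factor. Since the $a_i$ and $g_i$ are dual, $(\rho\iota)^*x-x$ lies in the divided power subalgebra on generators of lower degree. The ring is torsion-free, so $(\rho\iota)^*$ preserves divided powers. By induction on degree it is surjective, and hence bijective. Thus $\rho\iota$ is a homotopy equivalence. As $G$ is an $H$-space, $G\simeq Y\times L$, where $Y$ is the homotopy fibre of $\rho$.
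\end{proof}

For the rest of the paper, $X$ and $p$ are as in Theorem~\ref{main} unless stated otherwise. By the continuity of $\Pi$, we may fix $0<\varepsilon<\alpha$ with $p\geq\Pi(\varepsilon,b)$. Fix $r\geq1$. By Adams' work on the image of $J$ \cite{Ad}, there is a $j$ such that $\pi_j^s$ has a $\Z/p^r$-summand. Using this summand on each of many spheres follows Boyde's treatment of $S^m\vee S^n$ \cite{Bo}.

\begin{proof}[Proof of Theorem~\ref{main}~(a) and (c)]
By Theorem~\ref{retract}(a),
\[t_N(p^r)\geq\sum_{n=j+2}^{N-j-1}k_n\geq\sum_{n=j+2}^{N-j-1}\ell_n-O(e^{\varepsilon N}).\]
By Theorem~\ref{FHT}(a), for each $\delta>0$ the last sum exceeds $e^{(\alpha-\delta)N}$ once $N$ is large. As $\varepsilon<\alpha$, part (a) follows. For (c), take $m_k=k_{2k}$ in Theorem~\ref{retract}(b) and apply Corollary~\ref{ratcor}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}~(b)]
Let $\alpha_r=\li(E_r)$. Since $\dim E_r^n\geq\dim H^n(G;\Q)\geq\ell_n$, we have $\alpha_r\geq\alpha>\varepsilon$. As $E_r\cong B(QE_r)$, the Hilbert series of $E_r$ and $QE_r$ converge at the same points of $(0,1)$. So $\li(QE_r)=\alpha_r$. By \eqref{zcond}, $D(n)=O(e^{\varepsilon n})$. Hence, by Proposition~\ref{wedge}(b), the numbers $c_n=\dim\widetilde E_r^n(Z)$ satisfy $\limsup_n\frac1n\log c_n=\alpha_r$.

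The number of $\Z/p^r$-summands in a finitely generated $\Zp$-module $A$ is
\[\nu(A)=\mu(p^{r-1}A)-\mu(p^rA).\]
Suppose that the kernel and the cokernel of $A\to A'$ are each generated by at most $k$ elements. Then the same is true of $p^iA\to p^iA'$ for all $i$, so $|\nu(A)-\nu(A')|\leq2k$. By Theorem~\ref{approx},
\[|\nu(\pi_{n+1}(X))-\nu(\pi_n^s(Z))|\leq2e^{\varepsilon n}.\]
It therefore suffices to show that $\limsup_N\frac1N\log\sum_{n\leq N}\nu(\pi_n^s(Z))=\alpha_r$.

As $p$ is odd, the stable homotopy groups of a mod-$p^s$ Moore space are killed by $p^s$. So the wedge summands of $Z$ with $s<r$ contribute nothing. The remaining summands have $c_n$ cells of dimension $n$ in total. Each of them has a $\Z/p^r$-summand in its stable homotopy $j$ degrees above its bottom cell. For the Moore spaces this holds because the universal coefficient sequence splits at odd primes. So the $\limsup$ is at least $\alpha_r$.

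Applying Lemma~\ref{small} to a sphere of large dimension, with $z=e^{-\varepsilon}$, gives $\mu(\pi_i^s)\leq2e^{\varepsilon i}$. Therefore
\[\nu(\pi_n^s(Z))\leq2\sum_{i\leq n}c_ie^{\varepsilon(n-i)},\]
and the $\limsup$ is at most $\alpha_r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniform}]
Let $X$ be as in Theorem~\ref{uniform}. If $H_*(X;\Z)$ has no $p$-torsion then $b=b_0$, and $b_0\geq2$ as $X$ is rationally hyperbolic. By Corollary~\ref{ratcor}(b), $\alpha\geq c\log b\geq c\log2$, so
\[\Pi(\alpha,b)\leq2+\frac1c+\frac1{c\log2}\log\frac{320}{1-2^{-c}}.\]
The right side depends only on $d$. Any $p(d)$ exceeding this number, $5$ and $d$ will do.
\end{proof}

\begin{example}
A rationally elliptic complex has non-negative Euler characteristic \cite[Section 32]{FHT1}. So if $M$ is a closed simply-connected $d$-manifold with negative Euler characteristic, then $M$ is $\Z/p^r$-hyperbolic for all $r\geq1$ and all primes $p\geq p(d)$ at which $H_*(M;\Z)$ is torsion-free.
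\end{example}

\begin{example}
Let $X$ and $p$ be as in Theorem~\ref{main}, and suppose that $H_*(\Omega X;\Z)$ has no $p$-torsion. Then every page $E_r$ has the log index of $H_*(\Omega X;\Q)$, which is $\alpha$. Parts (a) and (b) give
\[\lim_{N\to\infty}\frac{\log t_N(p^r)}N=\li(\pi_*(X)\otimes\Q)\qquad\text{for every }r\geq1.\]
\end{example}

Finally, the argument uses the size of $p$ in two places. Proposition~\ref{split} needs $p$ to be large compared with the dimension; it fails for $S^4\cup_{\alpha_1}e^{2p+2}$, whose loop space has a nontrivial $\mathcal P^1$. Theorem~\ref{retract} is useful only when the error rate $\varepsilon$ is smaller than $\alpha$. A proof of Conjecture~\ref{conj} at the remaining primes would have to avoid both restrictions.

\begin{thebibliography}{BCHST}
\bibitem[Ad]{Ad} J.F. Adams, On the groups $J(X)$ IV, \emph{Topology} \textbf{5} (1966), 21--71.
\bibitem[An1]{An1} D.J. Anick, Hopf algebras up to homotopy, \emph{J. Amer. Math. Soc.} \textbf{2} (1989), 417--453.
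\bibitem[An2]{An2} D.J. Anick, Single loop space decompositions, \emph{Trans. Amer. Math. Soc.} \textbf{334} (1992), 929--940.
\bibitem[BCHST]{BCHST} S. Basu, S. Chenery, R. Huang, L. Stanton and S. Theriault, Local inertness of Poincar\'e duality complexes, arXiv:2608.17563.
\bibitem[BK]{BK} A.K. Bousfield and D.M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. \textbf{304}, Springer, 1972.
\bibitem[Bo]{Bo} G. Boyde, $p$-hyperbolicity of homotopy groups via $K$-theory, \emph{Math. Z.} \textbf{301} (2022), 977--1009.
\bibitem[Br1]{Br1} W. Browder, Torsion in $H$-spaces, \emph{Ann. of Math.} \textbf{74} (1961), 24--51.
\bibitem[Br2]{Br2} W. Browder, On differential Hopf algebras, \emph{Trans. Amer. Math. Soc.} \textbf{107} (1963), 153--176.
\bibitem[BS]{BS} R. Burklund, How big are the stable homotopy groups of spheres?, with an appendix joint with A. Senger, arXiv:2203.00670.
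\bibitem[Ca]{Ca} H. Cartan, \emph{Alg\`ebres d'Eilenberg--Mac Lane et homotopie}, S\'eminaire Henri Cartan \textbf{7}, 1954/55.
\bibitem[Co]{Co} F.R. Cohen, Splitting certain suspensions via self-maps, \emph{Illinois J. Math.} \textbf{20} (1976), 336--347.
\bibitem[CLM]{CLM} F.R. Cohen, T.J. Lada and J.P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. \textbf{533}, Springer, 1976.
\bibitem[Dw]{Dw} W.G. Dwyer, Strong convergence of the Eilenberg--Moore spectral sequence, \emph{Topology} \textbf{13} (1974), 255--265.
\bibitem[El]{El} B. Eldridge, Homotopy exponents of polyhedral products, arXiv:2605.08707.
\bibitem[FHT1]{FHT1} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Grad. Texts in Math. \textbf{205}, Springer, 2001.
\bibitem[FHT2]{FHT2} Y. F\'elix, S. Halperin and J.-C. Thomas, Exponential growth and an asymptotic formula for the ranks of homotopy groups of a finite 1-connected complex, \emph{Ann. of Math.} \textbf{170} (2009), 443--464.
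\bibitem[FHT3]{FHT3} Y. F\'elix, S. Halperin and J.-C. Thomas, Torsion primes in loop space homology, arXiv:math/0302139.
\bibitem[He]{He} H.-W. Henn, On the growth of homotopy groups, \emph{Manuscripta Math.} \textbf{56} (1986), 235--245.
\bibitem[Hu]{Hu} R. Huang, Local hyperbolicity, inert maps and Moore's conjecture, arXiv:2504.09787.
\bibitem[HT]{HT} R. Huang and S. Theriault, Exponential growth in the rational homology of free loop spaces and in torsion homotopy groups, arXiv:2105.04426.
\bibitem[HW]{HW} R. Huang and J. Wu, Exponential growth of homotopy groups of suspended finite complexes, \emph{Math. Z.} \textbf{295} (2020), 1301--1321.
\bibitem[MW]{MW} C.A. McGibbon and C.W. Wilkerson, Loop spaces of finite complexes at large primes, \emph{Proc. Amer. Math. Soc.} \textbf{96} (1986), 698--702.
\bibitem[MM]{MM} J.W. Milnor and J.C. Moore, On the structure of Hopf algebras, \emph{Ann. of Math.} \textbf{81} (1965), 211--264.
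\bibitem[Sc]{Sc} J.A. Scott, A torsion-free Milnor--Moore theorem, arXiv:math/0103223.
\bibitem[SV]{SV} L. Stanton and F. Vylegzhanin, Anick's conjecture for polyhedral products, arXiv:2506.15573.
\bibitem[St]{St} M. Stelzer, Hyperbolic spaces at large primes and a conjecture of Moore, \emph{Topology} \textbf{43} (2004), 667--675.
\end{thebibliography}

\end{document}
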